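\documentclass[10pt, leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CE}{\mathcal{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[The range problem for Smale spaces]{Baumslag-Solitar graphs and the range problem for $C^*$-algebras of Smale spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which $C^*$-algebras occur as the stable algebra of a mixing Smale space, and which occur as its Ruelle algebra. We also characterize the zeta functions of mixing Smale spaces. The examples are assembled from the correspondences that underlie the $C^*$-algebras of the Baumslag-Solitar groups. To show that there are no others, we prove a Perron-Frobenius theorem for the $K$-theory of an arbitrary mixing Smale space.
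\end{abstract}

\maketitle

\section{Introduction}

This paper solves the range problem for the stable algebras and the Ruelle algebras of mixing Smale spaces. Such a space gives rise to a \textit{stable algebra} $S$, an automorphism $\alpha$ of $S$, and the \textit{Ruelle algebra} $R = S \rtimes_\alpha \IZ$ (\cite{put}). Both algebras are classified by $K$-theoretic invariants (\cite{ps}, \cite{ds}, \cite{dgy}), but it has not been known which values these invariants take. Kaminker, Putnam and Whittaker proved that $K_*(R)$ is finitely generated, and conjectured that $K_*(S)$ has finite rank (\cite{kpw}). Proietti and Yamashita proved the conjecture (\cite{py}), and it follows that $K_0(R)$ and $K_1(R)$ have equal rank. In the other direction there are computations for particular families, some of them with torsion (\cite{tho}, \cite{dy}, \cite{cha}, \cite{putbin}). The recent dynamical models for arbitrary stable UCT Kirchberg algebras (\cite{es}, \cite{dps}) are not subject to the finiteness that hyperbolicity imposes.

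We show that every stable UCT Kirchberg algebra whose $K$-groups are finitely generated and of equal rank is a Ruelle algebra (Theorem \ref{t.ruelle}). For stable algebras finite rank is far from sufficient. Our main result (Theorem \ref{t.stable}) is that the invariants which occur are exactly
\[
K_0 = \varinjlim(\IZ^k, A) \oplus T_0, \qquad K_1 = \varinjlim(\IZ^l, B) \oplus T_1,
\]
where $A \ne (1)$ is any primitive matrix, $B$ is any square integer matrix, $T_0$ and $T_1$ are any finite abelian groups, and the trace is given by the Perron eigenvector of $A$. We also determine the possible automorphisms $\alpha_*$, up to passing to a power (Theorems \ref{t.perron} and \ref{t.realize}). Finally, we show that the classical restrictions on the numbers of periodic points of a mixing Smale space are the only ones (Theorem \ref{t.zeta}). The corresponding result for shifts of finite type is due to Kim, Ormes and Roush (\cite{kor}), and it is used in our proof.

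The idea behind the examples comes from Spielberg's study of the relation $ab^c = b^{\pm d}a$ in \cite{spi}. There $b$ acts on the boundary as an odometer with $d$ digits and carry $\pm c$. As a result the fixed-point algebra of the gauge action is not AF. Its $K$-theory is a stationary limit, with multiplier $d$ in degree zero and multiplier $\pm c$ in degree one. The second multiplier can be chosen independently of the first, and it can be negative. When $d > c$ the algebra comes from a Smale space. We insert such Baumslag-Solitar edges into a shift of finite type, and thereby add an integer matrix of arbitrary signs to its invariants. Torsion is obtained in a similar way from the generalized Baumslag-Solitar groups $\langle x,y \mid x^n = y^n \rangle$.

Graphs with Baumslag-Solitar edges were introduced by Katsura, who used them to model Kirchberg algebras (\cite{kat}, \cite{kat2}). That contracting examples give Ruelle algebras is known from \cite{bbghsw} and \cite{hw}, and Putnam's binary factors (\cite{putbin}) belong to the same circle of ideas. Theorem \ref{t.ruelle} is a short step from that work. The other results need further arguments, and the sources of their ingredients are indicated where they are used.

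The paper is arranged as follows. We begin by constructing the Smale space of a contracting graph and computing its $K$-theory. Next we count periodic points and characterize the zeta functions. We then turn to general mixing Smale spaces, and derive the restrictions on $K_*(S)$. In the last section we show that these restrictions are sufficient.

The rest of this introduction fixes notation and records the results that we quote. A \textit{Smale space} is a compact metric space $X$ with a homeomorphism $\varphi$ and a continuous bracket $[x,y]$, defined for $x$ close to $y$, such that
\[
[x,x] = x, \qquad [x,[y,z]] = [x,z] = [[x,y],z], \qquad \varphi[x,y] = [\varphi x, \varphi y]
\]
whenever both sides are defined. It is required that $\varphi$ uniformly contract the \textit{local stable sets} $\{y : [x,y] = y\}$, and that $\varphi^{-1}$ uniformly contract the \textit{local unstable sets} $\{y : [y,x] = y\}$. Two points are \textit{stably} (\textit{unstably}) \textit{equivalent} if their forward (backward) orbits are asymptotic. Thus $[x,y]$ is stably equivalent to $x$ and unstably equivalent to $y$. All of our Smale spaces are infinite, so that $\lambda = e^{h(\varphi)} > 1$ in the mixing case.

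Let $(X,\varphi)$ be mixing, and fix distinct periodic orbits $P$ and $Q$. Let $X^u(P)$ be the set of points unstably equivalent to a point of $P$, topologized by the local unstable sets, and define $X^s(Q)$ similarly. Stable equivalence on $X^u(P)$ is an \'etale groupoid $G^s$, and unstable equivalence on $X^s(Q)$ is an \'etale groupoid $G^u$. We put $S = C^*(G^s)$, $U = C^*(G^u)$, and $\alpha(a)(x,y) = a(\varphi^{-1}x, \varphi^{-1}y)$. The set $X^h = X^u(P) \cap X^s(Q)$ is countable and dense, and both algebras act faithfully on $\CH = \ell^2(X^h)$. Since $U$ is the stable algebra of $\varphi^{-1}$, our results apply equally to unstable algebras.

\begin{Theorem}
\label{t.known}
Let $(X,\varphi)$ be a mixing Smale space.
\begin{enumerate}
\item \label{t.known.a} $S$ and $U$ are separable and simple, satisfy the UCT, have finite nuclear dimension, and contain nonzero projections. Up to scaling they have unique densely defined lower semicontinuous traces $\tau$ and $\tau'$, and $\tau \circ \alpha = \lambda \tau$ (\cite{put}, \cite{ps}, \cite{ds}, \cite{dgy}).
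\item \label{t.known.b} $R$ is a stable UCT Kirchberg algebra (\cite{ps}).
\item \label{t.known.c} If $a \in S$ and $b \in U$, then $ab$ is compact, and $\| \alpha^n(a) b - b \alpha^n(a) \| \to 0$ as $n \to +\infty$ (\cite{kpw}, Section 6).
\end{enumerate}
\end{Theorem}

We need the following consequences of classification theory.

\begin{Theorem}
\label{t.classification}
\begin{enumerate}
\item \label{t.classification.a} Stable UCT Kirchberg algebras with isomorphic $K$-groups are isomorphic (Kirchberg and Phillips, \cite{phi}).
\item \label{t.classification.b} Let $D$ be unital, separable, simple and infinite-dimensional, with finite nuclear dimension and a unique tracial state. Then every element of $K_0(D)$ of positive trace is the class of a projection (\cite{win}, \cite{ror}). Those $D$ that satisfy the UCT are classified by $K_*(D)$, the class of the unit, and the trace $K_0(D) \to \IR$ (see \cite{tww}).
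\end{enumerate}
\end{Theorem}

By Theorem \ref{t.known}\eqref{t.known.a}, the second part applies to the unital corners of $S \otimes \CK$ and of $S \otimes U \otimes \CK$.

For a sequence $p = (p_n)_{n \ge 1}$ put $o_n(p) = \sum_{k \mid n} \mu(n/k) p_k$, where $\mu$ is the M\"obius function. If $p_n$ counts the fixed points of the $n$th power of a map, then $o_n(p)$ counts the points of least period $n$. The first part of the next theorem is from \cite{kor}. The second combines Krieger's embedding theorem with Nasu's masking lemma (\cite{lm}, Sections 10.1 and 10.2).

\begin{Theorem}
\label{t.symbolic}
\begin{enumerate}
\item \label{t.symbolic.a} Let $\lambda_1, \ldots, \lambda_m$ be nonzero complex numbers, and let $p_n = \sum_i \lambda_i^n$. Suppose that $\prod_i (1 - \lambda_i t) \in \IZ[t]$, that $\lambda_1$ is positive and exceeds $|\lambda_i|$ for $i > 1$, and that $o_n(p) \ge 0$ for all $n$. Then there is a primitive integer matrix $A$ with $\tr A^n = p_n$ for all $n$.
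\item \label{t.symbolic.b} Let $F$ and $F'$ be strongly connected finite graphs. Suppose that the edge shift of $F$ has smaller entropy than that of $F'$, and has at most as many points of each least period. Then $F$ is a subgraph of a finite graph whose edge shift is conjugate to that of $F'$.
\end{enumerate}
\end{Theorem}

If $\Phi$ is an endomorphism of an abelian group $G$, then $\varinjlim(G,\Phi)$ denotes the stationary limit, together with the automorphism induced by $\Phi$. For a finite covering $s$ we write $s_!$ for the transfer in $K$-theory. Recall that the transfer is functorial, and that it commutes with base change and with external products.

\section{The Smale space of a Baumslag-Solitar graph}

We work with topological graphs in the sense of Katsura. The contraction condition below is the one used by Nekrashevych to model expanding maps (\cite{nek}).

\begin{Definition}
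A \textit{contracting graph} $E$ consists of compact piecewise Euclidean complexes $E^0$ and $E^1$, a surjective locally isometric covering $s : E^1 \to E^0$, and a map $r : E^1 \to E^0$ with Lipschitz constant $\kappa < 1$. We use path metrics, with distinct components at infinite distance. Put
\[
\Phi_E = s_! r^* : K^*(E^0) \to K^*(E^0).
\]
Let $E^0_1, \ldots, E^0_k$ be the components of $E^0$. We let $A_E(i,j)$ be the cardinality of $s^{-1}(v) \cap r^{-1}(E^0_j)$ for any $v \in E^0_i$.
\end{Definition}

Let $\widetilde K^*(E^0)$ be the kernel of the rank map $K^*(E^0) \to \IZ^k$; it contains $K^1(E^0)$. Then $\Phi_E$ preserves $\widetilde K^*(E^0)$, and induces $A_E$ on $\IZ^k$. The \textit{sum} of two contracting graphs with the same vertex space is formed by taking the disjoint union of the edge spaces, and it has $\Phi = \Phi_E + \Phi_{E'}$. The Cartesian product of two contracting graphs is contracting, and it acts on external products by $\Phi_E \otimes \Phi_{E'}$.

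Let $Y$ be the space of sequences $(y_n)_{n \ge 0}$ in $E^1$ with $s(y_n) = r(y_{n+1})$, and let $\sigma$ be the left shift on $Y$. Let $X_E$ be the corresponding space of two-sided sequences, with left shift $\varphi$.

\begin{Lemma}
\label{l.smale}
Suppose that $A_E$ is primitive and $A_E \ne (1)$. Then $(X_E, \varphi)$ is a mixing Smale space, and $\dim X_E \le \dim E^0$.
\end{Lemma}

\begin{proof}
The map $\sigma$ is the pullback of $s$ along $y \mapsto r(y_0)$, so it is a surjective covering. Choose $\eps > 0$ such that $s$ preserves distances less than $\eps$, and choose $\nu \in (\kappa,1)$. Give $Y$ the metric
\[
d(y,y') = \sup_{n \ge 0} \nu^n \min\{ d(y_n,y_n'), \eps \}.
\]
If $d(y,y') < \nu\eps$, then $d(y_0,y_0') = d(r(y_1), r(y_1')) \le \nu\, d(y_1,y_1')$, and hence $d(\sigma y, \sigma y') = \nu^{-1} d(y,y')$. Thus $\sigma$ is open and locally expanding. The inverse limit of such a map is a Smale space (\cite{rue}, Chapter 7; \cite{wie}), and here the inverse limit is $X_E$.

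We claim that for each nonempty open $O \subseteq Y$ there is $n$ with $\sigma^n(O) = Y$. Choose $m$ with $A_E^m > 0$, and let $\Delta$ bound the diameters of the components of $E^0$. Let $y \in O$, $y' \in Y$ and $n \ge 1$. There is $y'' \in \sigma^{-m}(y')$ such that $r(y_0'')$ lies in the component of $r(y_n)$. Join $r(y_n)$ to $r(y_0'')$ by a curve of length at most $\Delta$, and lift it through $s$, starting at $y_{n-1}$. Apply $r$, lift again starting at $y_{n-2}$, and so on. The endpoints $w_j$ of the lifts satisfy $d(w_j,y_j) \le \kappa^{n-1-j}\Delta$, and $w_0 \cdots w_{n-1} y''$ is a point of $\sigma^{-n-m}(y')$. For $n$ large, independently of $y'$, this point is in $O$. This proves the claim, and it follows that $\varphi$ is mixing.

The space $Y$ is infinite, since the entries of $A_E^n$ are unbounded. It is the inverse limit of the spaces $E^n$ of paths of length $n$, which are finite covers of $E^0$. This gives the bound on the dimension.
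\end{proof}

The first half of the next proof is known (see \cite{dgmw}, \cite{dy}). We include it in order to keep track of $\alpha$.

\begin{Proposition}
\label{p.ktheory}
With the hypotheses of Lemma \ref{l.smale}, the stable algebra of $X_E$ satisfies
\[
(K_*(S), \alpha_*) \cong \varinjlim (K^*(E^0), \Phi_E).
\]
\end{Proposition}

\begin{proof}
The map $\pi : X_E^u(P) \to Y$, $\pi(x) = (x_n)_{n \ge 0}$, is a local homeomorphism. Its range is open and $\sigma$-invariant, so it is onto by the claim in the previous proof. Since $\sigma$ is expanding, $G^s$ is the increasing union of the open subgroupoids
\[
G_n = \{ (x,x') : \sigma^n \pi x = \sigma^n \pi x' \}.
\]
Let $\CE_n$ be the full Hilbert $C(Y)$-module obtained from $C_c(X_E^u(P))$ by summing over the fibers of $\sigma^n\pi$. Then $C^*(G_n) = \CK(\CE_n)$, so that $K_*(C^*(G_n)) = K^*(Y)$. The module $\CE_{n+1}$ is the tensor product of $\CE_n$ with the correspondence defining $\sigma_!$. Hence the inclusion $C^*(G_n) \subseteq C^*(G_{n+1})$ induces $\sigma_!$. Since $\pi\varphi = \sigma\pi$, the automorphism $\alpha$ carries $C^*(G_{n+1})$ onto $C^*(G_n)$, inducing the identity of $K^*(Y)$. Therefore $(K_*(S),\alpha_*) \cong \varinjlim(K^*(Y), \sigma_!)$.

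Let $\rho_n : Y \to E^n$ give the first $n$ edges, with $\rho_0(y) = r(y_0)$. Let $r_n$, $s_n : E^n \to E^0$ give the range of the first edge and the source of the last edge. The covering $\sigma^n$ is the pullback of $s_n$ along $\rho_0$. By base change,
\[
\sigma_!^n \rho_n^* = \rho_0^* (s_n)_! \qquad \text{and} \qquad (s_n)_! r_n^* = \Phi_E^n.
\]
In particular $\sigma_! \rho_0^* = \sigma_! \rho_1^* r^* = \rho_0^* \Phi_E$, so $\rho_0^*$ induces a map of the stationary limits. Now $K^*(Y) = \varinjlim K^*(E^n)$. Thus every class has the form $\rho_n^*\xi$, and the first formula shows that the induced map is onto. If $\rho_0^*\xi = 0$, then $r_n^*\xi = 0$ for some $n$, and so $\Phi_E^n \xi = 0$ by the second formula. Thus the induced map is one-to-one.
\end{proof}

\begin{Definition}
A \textit{Baumslag-Solitar graph} is a finite directed graph, in which every vertex emits an edge, and each edge $e$ is given a \textit{type} $(d_e,c_e)$ with $d_e \ge 1$ and $c_e \in \IZ$. We replace each vertex and each edge by a circle, and for an edge $e$ from $i$ to $j$ we put
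\[
s(e,w) = (i, w^{d_e}), \qquad r(e,w) = (j, w^{c_e}).
\]
Let $A(i,j) = \sum d_e$ and $B(i,j) = \sum c_e$, the sums being over the edges from $i$ to $j$. We call the graph \textit{contracting} if there are numbers $L_i > 0$ such that $|c_e| L_j < d_e L_i$ for all $i$, $j$ and every edge $e$ from $i$ to $j$.
\end{Definition}

In the contracting case we give the $i$th circle length $L_i$, and obtain a contracting graph $E$ with $A_E = A$.

\begin{Lemma}
\label{l.bs}
Let $E$ be a contracting Baumslag-Solitar graph.
\begin{enumerate}
\item \label{l.bs.a} $\Phi_E$ is given by $A$ on $K^0(E^0)$, and by $B$ on $K^1(E^0)$.
\item \label{l.bs.b} The number of fixed points of $\varphi^n$ on $X_E$ is $\tr A^n - \tr B^n$.
\end{enumerate}
\end{Lemma}

\begin{proof}
\eqref{l.bs.a}: Pullback by $w \mapsto w^c$ acts on $K^0(\IT)$ and $K^1(\IT)$ by $1$ and $c$. The transfer of $w \mapsto w^d$ acts by $d$ and $1$.

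\eqref{l.bs.b}: A fixed point consists of a closed path, with types $(d_i,c_i)$ for $i \in \IZ/n\IZ$, together with a solution in $\IT^n$ of the equations $w_i^{d_i} = w_{i+1}^{c_{i+1}}$. The solutions form the kernel of an endomorphism of $\IT^n$ with determinant $\prod d_i - \prod c_i$. This number is positive by the contraction condition, so it is the order of the kernel. Now sum over the closed paths.
\end{proof}

\begin{Remark}
For a single loop of type $(d,\pm c)$ with $d > c \ge 1$ we obtain the groups $\IZ[\frac1d]$ and $\IZ[\frac1c]$. These are the $K$-groups of the fixed-point algebra in \cite{spi}, Section 4. If every edge has type $(1,0)$, then $X_E$ is an ordinary edge shift. Edges of this type may be added to any contracting Baumslag-Solitar graph. They increase $A$ without changing $B$.
\end{Remark}

\section{Periodic points}

By Lemma \ref{l.bs}\eqref{l.bs.b}, the zeta function of $X_E$ is $\det(1 - tB) / \det(1 - tA)$. We wish to prescribe this quotient. The difficulty is that the edges which produce $B$ also contribute to $A$, and the prescribed function may leave no room for their short periodic orbits. We therefore spread these edges over a long period.

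\begin{Lemma}
\label{l.spread}
Let $M$ be an $l \times l$ integer matrix, $l \ge 1$, and let $\theta > 1$ exceed its spectral radius. For all large $N$ there is a strongly connected contracting Baumslag-Solitar graph, with matrices $A_0$ and $B_0$, such that
\begin{enumerate}
\item \label{l.spread.a} $\det(1 - tB_0) = \det(1 - t^N M^N)$.
\item \label{l.spread.b} $|\tr B_0^n| \le \tr A_0^n \le l N \theta^n$ for all $n$, and $\tr A_0^n = 0$ unless $N \mid n$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Take vertices $(i,m)$ with $1 \le i \le l$ and $0 \le m < N$. For $m < N-1$ put one edge of type $(1,1)$ from $(i,m)$ to $(i,m+1)$. From $(i,N-1)$ to $(j,0)$ put $1 + \max\{\pm M^N(i,j), 0\}$ edges of type $(2,\pm1)$, for each choice of sign. The graph is strongly connected, and the lengths $L_{(i,m)} = 2^{-m/N}$ show that it is contracting.

The matrices $B_0$ and $A_0$ are block cyclic of period $N$. All of their nonzero blocks but one are the identity. The remaining block is $M^N$ for $B_0$, and has entries $2|M^N(i,j)| + 4$ for $A_0$. For large $N$ the row sums of the latter are at most $\theta^N$. Both assertions follow.
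\end{proof}

\begin{Theorem}
\label{t.zeta}
Let $p = (p_n)_{n \ge 1}$ be a sequence of integers. There is a mixing Smale space on which $\varphi^n$ has exactly $p_n$ fixed points for every $n$ if and only if the following hold.
\begin{enumerate}
\item \label{t.zeta.a} $\zeta(t) = \exp \sum_n p_n t^n / n$ is a quotient of two polynomials in $1 + t\IZ[t]$.
\item \label{t.zeta.b} $p_n = \lambda^n + O(\theta^n)$ for some $\lambda > \theta > 1$.
\item \label{t.zeta.c} $o_n(p) \ge 0$ for all $n$.
\end{enumerate}
In this case the space may be taken to have dimension at most one.
\end{Theorem}

\begin{proof}
The necessity of \eqref{t.zeta.c} is clear, and that of \eqref{t.zeta.a} and \eqref{t.zeta.b} is classical (\cite{rue}, Chapter 7).

For the converse, write $\zeta(t) = \prod_j (1 - \mu_j t) / \prod_i (1 - \lambda_i t)$ in lowest terms. By \eqref{t.zeta.b}, the function $(1 - \lambda t)\zeta(t)$ has neither zeros nor poles in $|t| < \theta^{-1}$. After increasing $\theta$ slightly, we may therefore assume that $\lambda_1 = \lambda$, and that the other $\lambda_i$ and all $\mu_j$ have modulus less than $\theta$. Choose an integer matrix $M$, of size $l \ge 1$, with $\det(1 - tM) = \prod_j (1 - \mu_j t)$. Apply Lemma \ref{l.spread}, and put $b_n = \tr B_0^n$.

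We claim that if $N$ is large, then
\begin{equation}
\label{e.room}
o_n(p + b) \ge \tr A_0^n \qquad \text{for all } n. \tag{$*$}
\end{equation}
If $N \nmid n$, then $b_k = 0$ for every divisor $k$ of $n$, and \eqref{e.room} reduces to \eqref{t.zeta.c}. If $N \mid n$, then $|o_n(b)|$ and $\tr A_0^n$ are at most $l n^2 \theta^n$. Since $\lambda^{-n} o_n(p) \to 1$, we have $o_n(p) \ge 2 l n^2 \theta^n$ for all $n \ge N$ once $N$ is large. This proves the claim.

The numbers $p_n + b_n$ are the power sums of the list consisting of the $\lambda_i$, and of the $\omega\mu_j$ with $\omega^N = 1$ and $\omega \ne 1$. These are the reciprocal roots of
\[
\prod_i (1 - \lambda_i t) \cdot \det(1 + tM + \cdots + t^{N-1}M^{N-1}) \in \IZ[t].
\]
By \eqref{e.room} and Theorem \ref{t.symbolic}\eqref{t.symbolic.a}, there is a primitive matrix $A_1$ with $\tr A_1^n = p_n + b_n$.

The edge shift of $A_0$ has entropy at most $\log\theta$, while that of $A_1$ has entropy $\log\lambda$. By \eqref{e.room} and Theorem \ref{t.symbolic}\eqref{t.symbolic.b}, the ordinary graph with adjacency matrix $A_0$ is a subgraph of a graph $F$ whose edge shift is conjugate to that of $A_1$. Delete the vertices and edges of $F$ that lie on no two-sided infinite path. This does not affect the subgraph, and the adjacency matrix $A$ of $F$ is now primitive.

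Enlarge the Baumslag-Solitar graph of Lemma \ref{l.spread} by the remaining vertices of $F$, and by an edge of type $(1,0)$ for each remaining edge of $F$. The result is contracting, with matrices $A$ and $B_0 \oplus 0$. By Lemmas \ref{l.smale} and \ref{l.bs} it defines a mixing Smale space of dimension at most one, on which $\varphi^n$ has $(p_n + b_n) - b_n = p_n$ fixed points.
\end{proof}

\section{$K$-theory}

Throughout this section $(X,\varphi)$ is an arbitrary mixing Smale space. We show that $K_*(S)$ has the form found in Proposition \ref{p.ktheory}, although no graph need be present.

\begin{Definition}
Let $\alpha$ be a grading-preserving automorphism of an abelian group $K = K_0 \oplus K_1$. The pair $(K,\alpha)$ is \textit{stationary} if there is a finitely generated graded subgroup $H$ with $\alpha(H) \subseteq H$ and $K = \bigcup_{n \ge 0} \alpha^{-n}(H)$. Equivalently, $(K,\alpha)$ is the stationary limit of an endomorphism of a finitely generated graded group. It is a \textit{Perron system} if in addition $\alpha$ has an algebraically simple eigenvalue $\lambda > 1$ on $K \otimes \IR$, with eigenvector in $K_0 \otimes \IR$, and all other eigenvalues have modulus less than $\lambda$.
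\end{Definition}

We use the projection in $U \otimes S$ that underlies the duality class of \cite{kpw} (see also \cite{put}). Cover $X$ by finitely many open product boxes $O_1, \ldots, O_k$ with centers $g_i \in X^h$. Thus $x \mapsto ([g_i,x],[x,g_i])$ is a homeomorphism of $O_i$ onto $O_i^s \times O_i^u$, where the factors are neighborhoods of $g_i$ in its local stable and unstable sets. The inverse is $(y,z) \mapsto [z,y]$. We take the boxes so small that all brackets below are defined. Choose nonnegative $f_i \in C_c(O_i)$ with $\sum_i f_i^2 = 1$, and define $V_i : \CH \to \CH \otimes \CH$ by
\[
V_i \delta_x = f_i(x)\, \delta_{[g_i,x]} \otimes \delta_{[x,g_i]}.
\]
Then $V_i^*V_i$ is multiplication by $f_i^2$, so the column $V = (V_i)$ is an isometry. Let $p = VV^*$. Computations like those in the next lemma occur in the proof of duality in \cite{kpw}.

\begin{Lemma}
\label{l.isometry}
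\begin{enumerate}
\item \label{l.isometry.a} $p \in M_k(U \otimes S)$.
\item \label{l.isometry.b} The map $a \mapsto VaV^*$ is a $*$-homomorphism $S \to M_k(\CK \otimes S)$, and it induces the standard isomorphism in $K$-theory.
\item \label{l.isometry.c} For $a \in S$ we have $\| (\alpha^n(a) \otimes 1) V_i - V_i \alpha^n(a) \| \to 0$ as $n \to +\infty$.
\end{enumerate}
\end{Lemma}

\begin{proof}
\eqref{l.isometry.a}: The operator $V_iV_j^*$ annihilates $\delta_y \otimes \delta_z$ unless $(y,z) \in O_j^s \times O_j^u$, and in that case
\[
V_iV_j^* (\delta_y \otimes \delta_z) = (f_if_j)([z,y])\, \delta_{[g_i,y]} \otimes \delta_{[z,g_i]}.
\]
If $f_if_j \ne 0$, the graphs of $y \mapsto [g_i,y]$ and $z \mapsto [z,g_i]$ are open bisections of $G^u$ and $G^s$. Hence $V_iV_j^* \in C_c(G^u \times G^s)$.

\eqref{l.isometry.b}: Write $V_i \xi = \sum_{y \in X^h} \delta_y \otimes V_{i,y}\xi$. The operator $V_{i,y}$ is given by the function $f_i$ on the graph of $x \mapsto [x,g_i]$, restricted to the open subset $\{ x \in O_i : [g_i,x] = y \}$ of $X^u(P)$. Hence $V_{i,y} \in C_c(G^s)$. The map $x \mapsto [g_i,x]$ is locally constant on $O_i \cap X^u(P)$. So $\sum_{i,y} V_{i,y}^*V_{i,y}$ is a locally finite sum of functions on $X^u(P)$, and it converges strictly to $1$. Thus $V$ is an adjointable isometry from $S$ to the Hilbert module $\CH^k \otimes S$. It follows that $a \mapsto VaV^*$ is conjugate to a corner embedding by a multiplier partial isometry.

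\eqref{l.isometry.c}: We may assume that $a \in C_c(G^s)$. After applying a power of $\alpha$ and a partition of unity, we may assume that $a\delta_x = \xi(x)\delta_{h(x)}$. Here $\xi \in C_c(O)$ for a small open subset $O$ of a local unstable set, and $h(x) = [x,v]$ for a point $v$ near $O$. Then $\alpha^n(a)\delta_x = \xi_n(x)\delta_{h_n(x)}$, where $\xi_n = \xi \circ \varphi^{-n}$ and $h_n = \varphi^n h \varphi^{-n}$. The point $h_n(x)$ lies in the local stable set of $x$, and $d(h_n(x),x) \to 0$ uniformly.

Let $n$ be large, and suppose that one of the two operators in \eqref{l.isometry.c} does not annihilate $\delta_x$. Then $x$ or $h_n(x)$ lies in $\supp f_i$, so $x \in O_i$. Put $y = [g_i,x]$. This point is in the local unstable set of $x$, so $\varphi^{-n}x$ and $\varphi^{-n}y$ are exponentially close in $X^u(P)$. One of them is in $\supp \xi$. Hence both are in $O$, and $|\xi_n(x) - \xi_n(y)|$ is uniformly small. For $x'$, $y' \in O$ we have $h(y') = [y',h(x')]$. Since the backward orbits of $x$ and $y$ stay close, we may apply $\varphi^n$ to obtain $h_n(y) = [y,h_n(x)]$. Therefore
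\[
[g_i,h_n(x)] = [y,h_n(x)] = h_n(y) \qquad \text{and} \qquad [h_n(x),g_i] = [x,g_i].
\]
It follows that the difference of the two operators sends $\delta_x$ to
\[
\bigl( f_i(x)\xi_n(y) - f_i(h_n(x))\xi_n(x) \bigr)\, \delta_{h_n(y)} \otimes \delta_{[x,g_i]}.
\]
Distinct points $x$ give distinct basis vectors, and the coefficients tend to zero uniformly.
\end{proof}

For an abelian group $G$ let $G^\infty = \prod_{n \ge 0} G / \bigoplus_{n \ge 0} G$. We write $\times$ for the external product in $K$-theory.

\begin{Lemma}
\label{l.pairing}
For separable $C^*$-algebras $C$ there are graded homomorphisms
\[
\Psi_C : K_*(S \otimes U \otimes C) \to K_*(C)^\infty,
\]
natural with respect to $KK$-morphisms in the variable $C$, with the following properties. Put $\psi = \Psi_\IC$, which takes values in $\IZ^\infty$ and vanishes on odd classes.
\begin{enumerate}
\item \label{l.pairing.a} If $e$ is a projection, then $\psi([e])_n \ge 0$ for large $n$.
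\item \label{l.pairing.b} $\Psi_C(w \times y) = (\psi(w)_n\, y)_n$ for $w \in K_*(S \otimes U)$ and $y \in K_*(C)$.
\item \label{l.pairing.c} $\Psi_S(x \times [p]) = (\alpha_*^n x)_n$ for $x \in K_*(S)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By Theorem \ref{t.known}\eqref{t.known.c} and the nuclearity of $S$ and $U$, there is a $*$-homomorphism
\[
S \otimes U \otimes C \to \prod_n (\CK \otimes C) \Big/ \bigoplus_n (\CK \otimes C), \qquad a \otimes b \otimes c \mapsto (\alpha^n(a) b \otimes c)_n.
\]
A projection or unitary over the unitization of the quotient lifts to a sequence of projections or unitaries. For large $n$ their classes depend only on the class of the original element. This defines $\Psi_C$, and \eqref{l.pairing.a} is clear. The construction is natural for $*$-homomorphisms. Every $KK$-morphism is a product of $*$-homomorphisms and inverses of $*$-homomorphisms that are $KK$-equivalences (\cite{cun}), so it is natural for these too.

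By naturality it suffices to check \eqref{l.pairing.b} when $y$ is the generator for $C = \IC$ or for $C = C_0(\IT \setminus \{1\})$. The first case is trivial. In the second case both sides vanish for odd $w$, since $K_0(C) = 0$. The group $K_0(S \otimes U)$ is generated by classes of projections $e$. The class $[e] \times y$ is represented by $1 + e \otimes (z-1)$, whose image is $(1 + e_n \otimes (z-1))_n$ with $e_n$ of rank $\psi([e])_n$. This proves \eqref{l.pairing.b}.

Finally, $x \times [p]$ is the image of $x$ under $a \mapsto a \otimes p$. Composing with the $*$-homomorphism above gives $a \mapsto ((\alpha^n(a) \otimes 1)VV^*)_n$. By Lemma \ref{l.isometry}\eqref{l.isometry.c} this equals $a \mapsto (V\alpha^n(a)V^*)_n$. Now \eqref{l.pairing.c} follows from Lemma \ref{l.isometry}\eqref{l.isometry.b}.
\end{proof}

The limit in the next proof is a $K$-theoretic counterpart of the trace asymptotics of Killough and Putnam (\cite{kp}).

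\begin{Theorem}
\label{t.perron}
For every mixing Smale space, $(K_*(S),\alpha_*)$ is a Perron system. Its dominant eigenvalue is $\lambda = e^{h(\varphi)}$, and $\tau$ is the corresponding eigenfunctional.
\end{Theorem}

\begin{proof}
Since $S$ satisfies the UCT, it is $KK$-equivalent to a separable commutative $C^*$-algebra (\cite{rs}). The latter is an inductive limit of algebras with finitely generated $K$-theory. By continuity of $K$-theory there are one such algebra $C$, an element $\eta \in KK(C,S)$, and a class $p' \in K_0(U \otimes C)$, such that $[p] = (\mathrm{id} \otimes \eta)_* p'$. By Lemma \ref{l.pairing},
\[
(\alpha_*^n x)_n = \Psi_S(x \times [p]) = \eta_* \Psi_C(x \times p').
\]
Thus for every $x$, the element $\alpha_*^n x$ lies in the finitely generated group $H' = \eta_* K_*(C)$ for all large $n$. The subgroup $H = \bigcap_{n \ge 0} \alpha_*^{-n}(H')$ shows that the system is stationary.

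Let $\omega = \tau \otimes \tau'$, which is the unique trace on $S \otimes U$ up to scaling. Fix a nonzero projection $e \in S \otimes U$, scale $\tau'$ so that $\omega(e) = 1$, and put $c_n = \psi([e])_n$. Let $w \in K_0(S \otimes U)$. If $i/j < \omega(w)$ with $j > 0$, then $jw - i[e]$ is the class of a projection, by Theorem \ref{t.classification}\eqref{t.classification.b}. By Lemma \ref{l.pairing}\eqref{l.pairing.a} we have $\psi(w)_n \ge (i/j)c_n$ for large $n$. Applying this also to $-w$ gives
\begin{equation}
\label{e.asymptotic}
\psi(w)_n = c_n \bigl( \omega(w) + o(1) \bigr). \tag{$**$}
\end{equation}
We extend all traces by zero to odd classes, so that \eqref{e.asymptotic} holds for every $w$. Then $\omega(x \times z) = \tau(x)\tau'(z)$ for all $x$ and $z$. Indeed, if $x$ and $z$ are both odd, they are represented by unitaries over unital corners. In that case $x \times z$ is the image of the Bott class of $C(\IT^2)$, on which every trace vanishes.

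The Tor term in the K\"unneth theorem is a torsion group. Hence there are $m \ge 1$, and finitely many $z_j \in K_*(U)$ and $y_j \in K_*(S)$, with $m[p] = \sum_j z_j \times y_j$. Put
\[
v = \sum_j \tau'(z_j) y_j \in K_0(S) \otimes \IR.
\]
Then $\tau(v) = m (\tau' \otimes \tau)(p) > 0$, since $p$ is a nonzero projection over a simple algebra. By Lemma \ref{l.pairing} and \eqref{e.asymptotic}, for large $n$ we have
\[
m\, \alpha_*^n x = \sum_j \psi(x \times z_j)_n\, y_j = c_n \bigl( \tau(x) v + o(1) \bigr)
\]
in the finite-dimensional space $K_*(S) \otimes \IR$. Applying $\tau$, with $\tau(x) \ne 0$, we get $m\lambda^n = c_n(\tau(v) + o(1))$. Therefore $\lambda^{-n}\alpha_*^n$ converges to the rank-one idempotent $x \mapsto \tau(x) v / \tau(v)$. The statements about the eigenvalues follow.
\end{proof}

\begin{Remark}
The first paragraph of this proof gives a new proof of the finite rank theorem of \cite{py} for mixing Smale spaces. It uses neither Markov partitions nor Putnam's homology theory.
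\end{Remark}

\section{The range of the invariants}

We treat the Ruelle algebras first, since for them circles are enough.

\begin{Theorem}
\label{t.ruelle}
A $C^*$-algebra is isomorphic to the Ruelle algebra of a mixing Smale space if and only if it is a stable UCT Kirchberg algebra whose $K$-groups are finitely generated and of equal rank. The space may be taken to have dimension at most one.
\end{Theorem}

\begin{proof}
The kernel and cokernel of $1 - \Phi$ are unchanged on passing from a group $G$ to $\varinjlim(G,\Phi)$. If $G$ is finitely generated, they are finitely generated and of equal rank. So the necessity, which is due to \cite{ps}, \cite{kpw} and \cite{py}, also follows from Theorems \ref{t.known} and \ref{t.perron} and the Pimsner-Voiculescu sequence.

Conversely, let $G_0$ and $G_1$ be finitely generated abelian groups of rank $m$. For large $k \ge 2$ we can choose two $k \times k$ diagonal matrices $D$ and $B$ as follows. The matrix $D$ is nonnegative, with $D(1,1) = 1$ and $\coker D \cong G_0$. The matrix $1 - B$ is injective, and its cokernel is isomorphic to the torsion subgroup of $G_1$. Let $L \in SL_k(\IZ)$ be the product of the lower and upper triangular matrices of ones, and put $A = 1 + L^N D L^N$. Since $A(i,j) \ge L^N(i,1) L^N(1,j)$, for large $N$ we have $A(i,j) > 2|B(i,j)|$ for all $i$ and $j$.

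From $i$ to $j$ put $|B(i,j)|$ edges of type $(2, \operatorname{sign} B(i,j))$, and $A(i,j) - 2|B(i,j)|$ edges of type $(1,0)$. This Baumslag-Solitar graph is contracting, with all $L_i = 1$. By Proposition \ref{p.ktheory}, Lemma \ref{l.bs}\eqref{l.bs.a}, and the Pimsner-Voiculescu sequence,
\begin{align*}
K_0(R) &\cong \coker(1-A) \oplus \ker(1-B) \cong G_0, \\
K_1(R) &\cong \coker(1-B) \oplus \ker(1-A) \cong \coker(1-B) \oplus \IZ^m \cong G_1.
\end{align*}
Now apply Theorem \ref{t.classification}\eqref{t.classification.a}.
\end{proof}

For the stable algebras we require three lemmas. The first produces torsion. The covering of graphs used in it is a variant of the canonical completion of Haglund and Wise (\cite{hagwis}).

\begin{Lemma}
\label{l.torsion}
Let $n \ge 2$ and $i \in \{0,1\}$. There is a contracting graph $E$, with $E^0$ connected and of dimension $2+i$, such that $\varinjlim(\widetilde K^*(E^0), \Phi_E)$ is $\IZ/n\IZ$ in degree $i$, and is zero in the other degree.
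\end{Lemma}

\begin{proof}
We first treat $i = 0$. Let $\Theta$ be the graph with two vertices $u$ and $v$, and with edges $I_j$ from $u$ to $v$ for $j \in C_n = \IZ/n\IZ$. The group $C_n$ acts on $\Theta$ by translating the indices, and on $\IT$ by rotations. Let
\[
Z = (\Theta \times \IT)/C_n.
\]
Thus $Z$ is an annulus $[0,1] \times \IT$, each of whose ends is wrapped $n$ times around a circle. Its fundamental group is $\langle x,y \mid x^n = y^n \rangle$, and $H^1(Z) = \IZ$, $H^2(Z) = \IZ/n\IZ$. So $K^1(Z) = \IZ$, generated by the unitary $\gamma[t,z] = z^n$. Also $\widetilde K^0(Z) = \IZ/n\IZ$, generated by the Bott class $\beta$ of any open disc in the annulus.

Define a covering $s_\Theta : \Theta' \to \Theta$ of degree $n+1$ as follows. The vertices of $\Theta'$ are $u_*$, $v_*$, and $u_j$, $v_j$ for $j \in C_n$. The lifts of $I_j$ run from $u_*$ to $v_j$, from $u_j$ to $v_*$, and from $u_l$ to $v_l$ for $l \ne j$. Let $r_\Theta : \Theta' \to \Theta$ map the edge from $u_*$ to $v_j$ linearly onto the first half of $I_j$, and the edge from $u_j$ to $v_*$ onto the second half. Let it collapse all edges from $u_l$ to $v_l$ to the midpoint of $I_l$. Both maps are equivariant. Put $F^0 = Z$, $F^1 = (\Theta' \times \IT)/C_n$, and
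\[
s[t,z] = [s_\Theta(t), z^{n+1}], \qquad r[t,z] = [r_\Theta(t), z].
\]
Then $s$ is a covering, and $r$ has Lipschitz constant $\frac12$ for the lifted metric.

Let $O$ be a small open disc in $(0,\frac12) \times \IT$. Then $r$ maps $r^{-1}(O)$ homeomorphically onto $O$, and $s$ maps $r^{-1}(O)$ homeomorphically onto a disc in the annulus. Both maps preserve orientation. Therefore $\Phi_F\beta = \beta$. We also have $\Phi_F[\gamma] = m[\gamma]$ for some integer $m$.

We cancel $m$ with Baumslag-Solitar edges. Let $\iota : \IT \to Z$ parametrize the circle over $u$, with $\gamma \circ \iota = \mathrm{id}$. Define graphs $F_\pm$ on $Z$ by
\[
F_\pm^1 = \{ (x,w) \in Z \times \IT : w^2 = \gamma(x) \}, \qquad s(x,w) = x, \qquad r(x,w) = \iota(w^{\pm1}).
\]
These are contracting, since $\iota \circ \gamma$ does not increase lengths. As $r$ factors through a circle, $\Phi_{F_\pm}\beta = 0$. By base change and Lemma \ref{l.bs}\eqref{l.bs.a}, $\Phi_{F_\pm}[\gamma] = \pm[\gamma]$. Adding $|m|$ copies of $F_+$ or $F_-$ to $F$, we obtain a graph $E$ with $\Phi_E\beta = \beta$ and $\Phi_E[\gamma] = 0$, as required.

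Now we treat $i = 1$. The vertex space is $Z \times \IT$, and $K^*(Z \times \IT) = K^*(Z) \otimes K^*(\IT)$. Let $t$ generate $K^1(\IT)$. The reduced group is generated by
\[
\beta \otimes 1, \quad [\gamma] \otimes 1, \quad [\gamma] \otimes t, \quad \beta \otimes t, \quad 1 \otimes t.
\]
Write $\Phi_E(1) = q + q'\beta$, where $q \ge 1$ is the degree of the covering $E^1 \to Z$. Consider the product of $E$ with a loop of type $(n,1)$. It annihilates the first three generators, fixes $\beta \otimes t$, and sends $1 \otimes t$ to $(q + q'\beta) \otimes t$. Consider also the graph on $Z$ with $s$ the identity and $r$ constant, and take its product with a loop of type $(2,-1)$. This annihilates the first four generators, and sends $1 \otimes t$ to $-1 \otimes t$. The sum of the first product and $q$ copies of the second maps the reduced group into the subgroup generated by $\beta \otimes t$, and fixes $\beta \otimes t$. This element is odd and has order $n$.
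\end{proof}

\begin{Lemma}
\label{l.split}
Let $(K,\alpha)$ be stationary, and let $T = T_0 \oplus T_1$ be the torsion subgroup of $K$. Then $T$ is finite, and $K_i/T_i \cong \varinjlim(\IZ^{l_i}, M_i)$ for nonsingular integer matrices $M_i$. For all sufficiently divisible $N$,
\[
(K,\alpha^N) \cong (T,\mathrm{id}) \oplus (K/T, \alpha^N).
\]
\end{Lemma}

\begin{proof}
Let $H$ be as in the definition. Since $\alpha$ is injective, it permutes the finite torsion subgroup of $H$, and so this subgroup is all of $T$. Let $M_i$ be the matrix of $\alpha$ on $H_i/T_i$. A finite pure subgroup is a direct summand, so there is a graded retraction $K \to T$. There are only finitely many of these, because $K/|T|K$ is a direct limit of finite groups of bounded order. They are permuted by conjugation by $\alpha$. Hence some power of $\alpha$ commutes with one of them and acts trivially on $T$.
\end{proof}

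The next lemma is a quantitative form of a result of Handelman (\cite{han}).

\begin{Lemma}
\label{l.positive}
Let $M$ be an $l \times l$ integer matrix with an algebraically simple eigenvalue $\lambda > 1$ that exceeds the moduli of the other eigenvalues. For every large $k$ there is $c > 0$ with the following property. For all large $N$ there is a $k \times k$ integer matrix $A$, with all entries at least $c\lambda^N$, such that $\varinjlim(\IZ^k,A) \cong \varinjlim(\IZ^l,M^N)$.
\end{Lemma}

\begin{proof}
There are a column $v$ and a row $f$ with $fv = 1$ and $\lambda^{-N}M^N \to vf$. Choose $x_1, \ldots, x_l \in \IZ^l$, with $fx_j > 0$, whose cone contains $v$ in its interior. Adjoin vectors $x_{l+1}, \ldots, x_k$, with $fx_j > 0$, so that the whole list generates $\IZ^l$; repetitions are allowed. Then $v = \sum_j t_j x_j$ with all $t_j > 0$. Let $J : \IZ^k \to \IZ^l$ have columns $x_j$, and let $J'$ be an integer right inverse of $J$. Let $t$ be the column $(t_j)$.

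Let $L'$ be obtained by rounding the entries of $\lambda^N tf$ to integers. Then $M^N - JL' = o(\lambda^N)$. Hence $L = L' + J'(M^N - JL')$ satisfies
\[
JL = M^N \qquad \text{and} \qquad L = \lambda^N tf + o(\lambda^N).
\]
Put $A = LJ$. Its entries are $\lambda^N t_i\, fx_j + o(\lambda^N)$, and $J$ induces the required isomorphism.
\end{proof}

\begin{Theorem}
\label{t.realize}
Let $(K,\alpha)$ be a Perron system. There are $N \ge 1$ and a mixing Smale space of dimension at most three such that $(K_*(S),\alpha_*) \cong (K,\alpha^N)$. If $K$ is torsion-free, the dimension may be taken to be at most one.
\end{Theorem}

\begin{proof}
Let $T$, $M_0$, $M_1$ and $l_1$ be as in Lemma \ref{l.split}. Write $T_0$ and $T_1$ as direct sums of nontrivial cyclic groups, and for each summand take the graph given by Lemma \ref{l.torsion}. Let $E^0$ be the disjoint union of the vertex spaces of these graphs, of $l_1$ circles of length one, and of some isolated points. We take enough points that the number $k$ of components is admissible in Lemma \ref{l.positive} for $M_0$. For large $N$ let $A$ be the matrix given by that lemma.

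We give $E$ edges of three kinds. First we take the edges of the graphs from Lemma \ref{l.torsion}. Second, from the $i$th circle to the $j$th circle we put $|M_1^N(i,j)|$ edges of type $(2, \operatorname{sign} M_1^N(i,j))$. The spectral radius of $M_1$ is less than $\lambda$, so these two kinds contribute $o(\lambda^N)$ to each entry of $A_E$. Thus for large $N$ they contribute less than the corresponding entry of $A$. Third, we add \textit{constant edges} until $A_E = A$. A constant edge from $E^0_i$ to $E^0_j$ is a copy of $E^0_i$, on which $s$ is the identity and $r$ is a constant map into $E^0_j$.

The graph $E$ is contracting, and by Lemma \ref{l.smale} it defines a mixing Smale space of the stated dimension. Constant edges act by zero on $\widetilde K^*(E^0)$. By Lemmas \ref{l.bs} and \ref{l.torsion}, the limit of the reduced groups is therefore $T_0$ in degree zero, and $T_1 \oplus \varinjlim(\IZ^{l_1}, M_1^N)$ in degree one. By Proposition \ref{p.ktheory} there is an equivariant exact sequence
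\[
0 \longrightarrow \varinjlim(\widetilde K^*(E^0), \Phi_E) \longrightarrow K_*(S) \longrightarrow \varinjlim(\IZ^k,A) \longrightarrow 0.
\]
Hence the torsion subgroup of $K_*(S)$ is isomorphic to $T$, and the quotient by it is isomorphic to $(K/T,\alpha^N)$. Applying Lemma \ref{l.split} to both systems, we find $N'$ with $(K_*(S),\alpha_*^{N'}) \cong (K,\alpha^{NN'})$. Finally, $(X_E,\varphi^{N'})$ is a mixing Smale space with the same stable algebra, and its automorphism is the $N'$th power of the original one.
\end{proof}

We can now identify the stable algebras. For a primitive matrix $A$, a \textit{Perron functional} on $\varinjlim(\IZ^k,A)$ is a nonzero homomorphism to $\IR$ that is multiplied by the spectral radius of $A$ under the canonical automorphism. It is unique up to a scalar.

\begin{Theorem}
\label{t.stable}
A separable unital $C^*$-algebra $D$ is Morita equivalent to the stable algebra of a mixing Smale space if and only if the following hold.
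\begin{enumerate}
\item \label{t.stable.a} $D$ is simple, satisfies the UCT, and has finite nuclear dimension and a unique tracial state.
\item \label{t.stable.b} There are a primitive integer matrix $A \ne (1)$, a square integer matrix $B$, finite abelian groups $T_0$ and $T_1$, and isomorphisms
\[
K_0(D) \cong \varinjlim(\IZ^k,A) \oplus T_0, \qquad K_1(D) \cong \varinjlim(\IZ^l,B) \oplus T_1,
\]
under which the trace restricts to a Perron functional on $\varinjlim(\IZ^k,A)$.
\end{enumerate}
Every stable algebra is Morita equivalent to such a $D$, and all choices of $A$, $B$, $T_0$ and $T_1$ occur.
\end{Theorem}

\begin{proof}
By Theorem \ref{t.known}\eqref{t.known.a}, every stable algebra has a full unital corner, and every unital algebra Morita equivalent to it satisfies \eqref{t.stable.a}. Condition \eqref{t.stable.b} follows from Theorem \ref{t.perron} and Lemmas \ref{l.split} and \ref{l.positive}.

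Conversely, let $A$, $B$, $T_0$ and $T_1$ be given, and let $K$ be the graded group displayed in \eqref{t.stable.b}. Choose $m$ so that the spectral radius of $A^m$ exceeds that of $B$. The automorphism given by $A^m$, by $B$, and by the identity on $T_0$ and $T_1$, makes $K$ a Perron system. Theorem \ref{t.realize} gives a mixing Smale space and an isomorphism $K \cong K_*(S)$ that carries a power of this automorphism to $\alpha_*$. By Theorem \ref{t.perron}, the trace $\tau$ corresponds to a Perron functional.

Now suppose that $D$ satisfies \eqref{t.stable.a} and \eqref{t.stable.b} with these data. We have an isomorphism $\chi : K_*(D) \to K_*(S)$ such that $\tau \circ \chi$ is a nonzero multiple of the trace of $D$. Replacing $\chi$ by $-\chi$ if necessary, we may assume that the multiple is positive. By Theorem \ref{t.classification}\eqref{t.classification.b}, $\chi[1]$ is the class of a projection $e \in S \otimes \CK$. The algebra $D$ is infinite-dimensional, since the range of its trace on $K_0(D)$ is invariant under division by a number greater than one. The same theorem now gives $D \cong e(S \otimes \CK)e$.
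\end{proof}

\begin{Remark}
The dimension bound in Theorems \ref{t.zeta} and \ref{t.ruelle} is best possible. A zero-dimensional Smale space is a shift of finite type, so its zeta function has no zeros and $K_1(R)$ is free. We do not know whether the bound in Theorem \ref{t.realize} is sharp, nor which Perron systems occur there with $N = 1$. The value of $N$ has no bearing on Theorem \ref{t.stable}, since $\varphi$ and its powers have the same stable algebra.
\end{Remark}

\end{document}
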